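\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\topic}[1]{\par\medskip\refstepcounter{equation}%
\noindent(\theequation)\ \textit{#1}\ }

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tZ}{\widetilde Z}

\begin{document}

\title{\textbf{Signs of Pontryagin products in the $K$-theory of loop groups}}
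\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We identify the Schubert structure constants of the Pontryagin product on
the equivariant $K$-homology of a based loop group with Hodge numbers, up to
an explicit sign. The statement concerns motivic Chern classes, and its two
extreme cases are the positivity conjectures of Lam--Schilling--Shimozono and
of Kumar. A variant of the argument proves the positivity conjecture for the
equivariant quantum $K$-theory of every flag variety $G/P$.
\end{abstract}

\section*{Introduction}

Let $G_c$ be a compact, simple, simply connected Lie group, with
complexification $G$. Group multiplication makes the twisted equivariant
$K$-theory of $G_c$ into a ring, which Freed, Hopkins and Teleman identified
with the Verlinde ring \cite{fht,fht3}. In the last computation of \cite{fht}
they use the positivity of this Pontryagin product, and point out that they
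have no topological explanation for it.

The same question can be asked of a more basic ring, the equivariant
$K$-homology of the based loop group $\Omega G_c$. The twistings of all levels
are characters of this one ring (\S\ref{twist}). It has natural bases indexed
by Schubert cells, and here the positivity itself has been conjectural. Lam,
Schilling and Shimozono \cite{lss} predicted that the structure constants
alternate in sign in the basis of ideal sheaves of Schubert boundaries. Kumar
\cite{kumar2} made the equivariant prediction for structure sheaves of
Schubert varieties. By a theorem of Kato \cite{kato}, the latter constants are
those of the quantum $K$-theory of $G/B$. For a general flag variety $G/P$,
alternation of signs in quantum $K$-theory is a conjecture going back to
\cite{lm,bm}; it was proved non-equivariantly for minuscule varieties and
quadrics in \cite{bcmp}.

We prove these conjectures, equivariantly and in all types. Part~I treats the
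loop group. The main result, Theorem~\ref{main}, multiplies the motivic Chern
classes of Schubert cells, which depend on a parameter $q$. The structure
constants turn out to be Hodge polynomials of certain relative cohomology
groups. These groups vanish outside the middle degree, for the topological
reason that an affine variety has no cohomology above its dimension. The lowest
and highest powers of $q$ give the two conjectures on $\Omega G_c$
(Corollary~\ref{cor}). In Part~II we explain the relation to twisted
$K$-theory, prove the conjecture for quantum $K$-theory of $G/P$
(Theorem~\ref{qk}), and work out the case of $\mathrm{SU}(2)$.

We owe several ideas to earlier work on cup products. Brion \cite{brion}
deduced the signs in $K(G/P)$ from a vanishing theorem. Anderson, Griffeth and
Miller \cite{agm} made this equivariant, and our \S\ref{signs} adapts their use
of approximate classifying spaces. The cup product on Kac--Moody flag
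varieties is treated in \cite{bk}. Opposite boundary conditions were used by
Sch\"urmann, Simpson and Wang \cite{ssw} to prove positivity for Segre classes
of Schubert cells. The duality of motivic Chern classes in finite type is due
to \cite{amss}, and variables like our $s_i$ appear in \cite{kzj}. What we add
is a geometry to which such arguments apply for the Pontryagin and quantum
products: bundles on a three-pointed sphere, as in the fusion construction of
Beilinson and Drinfeld \cite{bd}, and Givental's contraction of stable maps
\cite{giv1}.

Two limits of the results should be stated. They give no combinatorial rule
for the constants. Nor do they give a new proof that fusion coefficients are
non-negative: those belong to a different basis of a different ring.

\subsection*{Notation:} Varieties are complex. We fix opposite Borel subgroups
$B,B^-\subset G$, with unipotent radicals $U,U^-$; the roots of $B$ are
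positive. The centre of $G$ will act trivially throughout, so $T$ denotes the
\emph{adjoint} maximal torus, and $R_T=\bZ[e^{\pm\alpha_1},\dots,
e^{\pm\alpha_r}]$ for the simple roots $\alpha_i$. For a vector bundle $V$ we
write $\lambda(V)=\sum_p(-q)^p[\Lambda^pV]$. This extends multiplicatively to
virtual bundles, as a power series in $q$.

\part{The Pontryagin product}

\section{The idea}

A based loop in $G_c$ can be viewed as a modification, at one point, of the
trivial $G$-bundle on $\bP^1$. Two loops modify the bundle at two points, and
the Pontryagin product is obtained by bringing these points together. There is
no need to carry out this collision. The classes dual to the Schubert basis
live on the stack of bundles on $\bP^1$, where they are attached to the strata
of given splitting type. We can therefore pair them directly with bundles
modified at two distinct points.

A structure constant then becomes an Euler characteristic over the locus in a
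product of two Schubert varieties where the modified bundle has a given type.
This locus has two boundaries. One comes from the Schubert varieties, and the
other from the more unstable bundles. Removing either boundary leaves an affine
variety. One of these two facts kills the relevant cohomology below the middle
degree, and the other kills it above.

\section{The main result}

\topic{Schubert classes.}
Let $\Gr=G(\!(z)\!)/G[[z]]$ be the affine Grassmannian, the algebraic model
of $\Omega G_c$. Let $\Fl=G(\!(z)\!)/I$ be the affine flag variety, where
$I\subset G[[z]]$ is the pre-image of $B$. We let $\cF$ stand for either of
them. The $T$-fixed points $w\in\cF$ label the $I$-orbits $X_w^\circ$. These
are affine spaces of dimension $\ell(w)$, with projective closures $X_w$. Write
$K_0^T(\cF)$ for the direct limit of the Grothendieck groups of equivariant
coherent sheaves on the $X_w$.

A reduced word for $w$ gives a Bott--Samelson resolution $\pi:\tX_w\to X_w$.
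The complement $\partial$ of $X_w^\circ$ in $\tX_w$ is a simple normal
crossing divisor. Define
\[
O_w=\pi_*[\cO],\qquad I_w=\pi_*[\cO(-\partial)],\qquad
C_w=\pi_*\Big(\lambda\big(\Omega^1(\log\partial)\big)\cdot
[\cO(-\partial)]\Big).
\]
The first two are the classes of $\cO_{X_w}$ and of the ideal sheaf of
$X_w\setminus X_w^\circ$ \cite{kumar1,lss}; each family is an $R_T$-basis. The
third is the \emph{motivic Chern class} of the cell \cite{bsy}, whose usual
parameter is $y=-q$. It interpolates between the other two:
\begin{equation}\label{ends}
C_w=I_w+\cdots+q^{\ell(w)}\,\bD O_w ,
\end{equation}
where $\bD$ is Grothendieck--Serre duality. The restriction of $C_w$ to
$X_w^\circ$ is $\prod(1-qe^\gamma)$, the product over the cotangent weights
$\gamma$ of the cell. So the $C_w$ form a basis once these factors are
inverted, and in particular over $R_T[[q]]$.

\topic{The product.}\label{product}
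Multiplication of loops gives an $R_T$-bilinear map
\[
K_0^T(\Gr)\times K_0^T(\cF)\longrightarrow K_0^T(\cF).
\]
For $\cF=\Gr$ this is the Pontryagin ring, and for $\cF=\Fl$ it is a module
over that ring \cite{lss}. By the localisation theorem, the map is determined
by its values on fixed points, which are $[z^\mu]\cdot[w]=[z^\mu w]$ for
co-roots $\mu$ and their integral combinations. For fixed points $u\in\Gr$ and
$v\in\cF$, write
\[
C_u\cdot C_v=\sum\nolimits_w c_{uv}^w\,C_w,\qquad
d=\ell(u)+\ell(v)-\ell(w).
\]
The $c_{uv}^w$ are rational functions. We expand them around the identity of
$T$, in the variables
\[
s_i=\frac{e^{\alpha_i}-1}{1-qe^{\alpha_i}},\qquad\text{so that}\quad
e^{\alpha_i}=\frac{1+s_i}{1+qs_i}.
\]

\begin{theorem}\label{main}
We have
\[
(-1)^d\,c_{uv}^w=\sum\nolimits_{J\in\bZ_{\ge0}^r}h_J(q)\,
s_1^{J_1}\cdots s_r^{J_r},
\]
where $h_J$ is a polynomial with non-negative integer coefficients, of degree
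at most $d+|J|$. More precisely, $h_J(q)=\sum_pq^p\dim\gr_F^pH_J$, where $H_J$
is the middle cohomology of a pair of varieties of dimension $d+|J|$ whose
other cohomology groups vanish.
\end{theorem}

The pairs are constructed in \S\S\ref{signs}--\ref{bundles}; they are empty if
$d+|J|<0$.

\begin{corollary}\label{cor}
The coefficient of $I_w$ in $I_u\cdot I_v$, and that of $O_w$ in
$O_u\cdot O_v$, both lie in
\[
(-1)^d\,\bZ_{\ge0}\big[e^{\alpha_1}-1,\dots,e^{\alpha_r}-1\big].
\]
Apart from the sign $(-1)^d$, the monomial $\prod(e^{\alpha_i}-1)^{J_i}$ has
coefficient $\dim\gr_F^0H_J$ in the first, and $\dim\gr_F^{d+|J|}H_J$ in the
second.
\end{corollary}

\begin{remark}
For $\cF=\Gr$, the first statement is the equivariant form of the conjecture
of \cite[\S6]{lss} on products, and the second is the conjecture of
\cite{kumar2}. For $\cF=\Fl$ and $v=1$, the first statement gives the other
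sign conjecture of \cite[\S6]{lss}, on the expansion of $I_u$ in the affine
$0$-Hecke ring.
\end{remark}

To deduce the corollary we need an elementary fact.

\begin{lemma}\label{poly}
A real Laurent polynomial whose Taylor coefficients at $(1,\dots,1)$ are all
non-negative is a polynomial.
\end{lemma}

\begin{proof}
Give all variables but one generic real values slightly greater than $1$. In
the remaining variable $x$, the Taylor coefficients at $1$ are non-negative. If
the radius of convergence were finite, Pringsheim's theorem would give a
singularity at some real $x>1$. So there is no pole at $x=0$.
\end{proof}

\begin{proof}[Proof of (\ref{cor}), assuming (\ref{main})]
For the $I_w$, put $q=0$ and apply Lemma~\ref{poly}.

For the $O_w$, use the basis $q^{-\ell(w)}C_w$, which by \eqref{ends}
specialises to $\bD O_w$ at $q^{-1}=0$. Its structure constants are
$q^{-d}c_{uv}^w$. Their denominators are products of factors
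$1-q^{-1}e^{-\gamma}$, so they are regular along $q^{-1}=0$. Put $t_i=qs_i$,
so that $e^{\alpha_i}=(1+q^{-1}t_i)/(1+t_i)$. The coefficient of $t^J$ in
$(-1)^dq^{-d}c_{uv}^w$ is $q^{-d-|J|}h_J(q)$. At $q^{-1}=0$ this becomes
$\dim\gr_F^{d+|J|}H_J$, and $t_i$ becomes $e^{-\alpha_i}-1$.

Finally, $\bD$ inverts the characters of $T$ and fixes the classes of fixed
points, so it respects the product. Apply $\bD$, and then Lemma~\ref{poly}.
\end{proof}

\section{Affine varieties and signs}\label{signs}

\topic{Two boundaries.}
Let $Y$ be a smooth variety, and let $E,E'$ be reduced divisors without common
components, whose sum has simple normal crossings. Set
$Y^\circ=Y\setminus(E\cup E')$ and
\[
\begin{aligned}
\Lambda(Y;E,E')&=\lambda\big(\Omega^1_Y(\log(E+E'))\big)\cdot[\cO(-E)],\\
H^*(Y;E,E')&=H^*(Y\setminus E',\,E\setminus E';\bQ).
\end{aligned}
\]
Suppose that $Y$ is projective. The complex $\Omega^\bullet_Y(\log(E+E'))(-E)$
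computes the complexification of $H^*(Y;E,E')$, and its Hodge spectral sequence
degenerates \cite[\S3]{ev}. Hence
\begin{equation}\label{hodge}
\chi\big(Y,\Lambda(Y;E,E')\big)=\sum\nolimits_{i,p}(-1)^iq^p
\dim\gr_F^pH^i(Y;E,E').
\end{equation}
Let $k,k'$ be the inclusions of $Y^\circ$ in $Y\setminus E$ and in
$Y\setminus E'$. The divisors are transverse, so extension by zero across $E$
commutes with direct image across $E'$. This gives two descriptions,
\begin{equation}\label{two}
H^*(Y;E,E')=H_c^*(Y\setminus E,\,Rk_*\bQ)=H^*(Y\setminus E',\,k'_!\bQ).
\end{equation}

\begin{lemma}\label{artin}
Let $Y$ be projective, of pure dimension $n$. Suppose there are proper maps
$Y\setminus E\to Q$ and $Y\setminus E'\to Q'$ to affine varieties, each
injective on $Y^\circ$. Then $H^i(Y;E,E')=0$ for $i\ne n$.
\end{lemma}

\begin{proof}
The diagonal embeds $Y^\circ$ as a closed subvariety of
$(Y\setminus E)\times(Y\setminus E')$. So $Y^\circ\to Q\times Q'$ is proper and
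injective, hence finite, and $Y^\circ$ is affine. The maps $\iota:Y^\circ\to Q$
and $\iota':Y^\circ\to Q'$ are therefore affine and quasi-finite. It follows
that $R\iota_*\bQ[n]$ and $R\iota'_!\bQ[n]$ are perverse \cite[4.1.3]{bbd}. By
\eqref{two} and properness,
\[
H^*(Y;E,E')=H^*_c(Q,R\iota_*\bQ)=H^*(Q',R\iota'_!\bQ).
\]
By Artin's vanishing theorem \cite[4.1.1--2]{bbd}, the middle term vanishes in
degrees below $n$, and the last one in degrees above $n$.
\end{proof}

\topic{Equivariant version.}\label{setup}
Let $\beta_1,\dots,\beta_r$ be a basis of the characters of $T$. Let $A$ be a
$T$-module whose weights are non-negative combinations of the $\beta_i$. Let
$f:\cY\to A$ be a projective equivariant map, with $\cY$ smooth of pure
dimension $\dim A+d$, and let $E,E'\subset\cY$ be invariant divisors as above.
Restriction to the origin identifies $K_T(A)$ with $R_T$, and we define
\[
c=f_*\Lambda(\cY;E,E')\big/\lambda(\Omega^1_A)\ \in R_T[[q]].
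\]
Expand it as $c=\sum c_J(q)s^J$, where now
$s_i=(e^{-\beta_i}-1)/(1-qe^{-\beta_i})$.

Fix $J$, and put $P=\prod_i\bP^{J_i}$. Over $P$ there is a principal $T$-bundle
for which the character $\beta_i$ gives the line bundle $\cO(1)$ of the $i$th
factor. A subscript $P$ will denote associated bundles. In each factor of
positive dimension choose two distinct hyperplanes. The first choices make up a
divisor $H$ on $P$, and the second a divisor $H'$.

The vector bundle $A_P$ is generated by its sections. For a general section
$\theta$, define
\[
Y_J=\cY_P\times_{A_P}\theta(P).
\]
We keep the names $E,E',H,H'$ for the divisors induced on $Y_J$. The evaluation
map $H^0(P,A_P)\times P\to A_P$ is smooth, and so is its restriction over each
stratum of $H+H'$. By generic smoothness in $\theta$, the projective variety
$Y_J$ is smooth, of pure dimension $d+|J|$ if non-empty, and $E+E'+H+H'$ has
simple normal crossings on it.

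\begin{lemma}\label{mix}
$(-1)^{|J|}c_J(q)=\chi\big(Y_J,\Lambda(Y_J;E+H,E'+H')\big)$.
\end{lemma}

\begin{proof}
Map $R_T[[q]]$ to $K(P)[[q]]$ by associated bundles, and put
$\int\xi=\chi\big(P,\xi\cdot\Lambda(P;H,H')\big)$.

The image of $-s_i$ is the class of a general hyperplane in the $i$th factor,
divided by $\lambda$ of its conormal bundle. So $\int(-s)^{J'}$ vanishes unless
$J'\le J$, and otherwise equals the expression \eqref{hodge} for a general
product of subspaces $\prod\bP^{J_i-J'_i}$. The cohomology in question is a
tensor product, to which a factor of dimension $m>0$ contributes
$H^*(\bC^m,\bC^{m-1})=0$. Hence $\int(-s)^{J'}=\delta_{JJ'}$, and
$\int c=(-1)^{|J|}c_J$.

On the other hand, $Y_J$ is cut out transversally in $\cY_P$, with normal
bundle pulled back from $A_P$. Thus direct image commutes with restriction to
$\theta(P)$. Moreover, in $K(Y_J)$,
\[
\Omega^1_{Y_J}\big(\log(E+E'+H+H')\big)=
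\Omega^1_{\cY}\big(\log(E+E')\big)_P-(\Omega^1_A)_P+
\Omega^1_P\big(\log(H+H')\big).
\]
The projection formula now identifies $\int c$ with the right-hand side of the
lemma.
\end{proof}

\begin{proposition}\label{equiv}
Suppose that $\cY\setminus E$ and $\cY\setminus E'$ have proper equivariant
maps over $A$ to affine $T$-varieties $Q$ and $Q'$, each injective on
$\cY^\circ$. Then $H^*(Y_J;E+H,E'+H')$ is concentrated in degree $d+|J|$. If
$H_J$ denotes this group, then $(-1)^dc_J=\sum_pq^p\dim\gr^p_FH_J$.
\end{proposition}

\begin{proof}
The variety $Y_J\setminus(E\cup H)$ maps properly to
$Q_P\times_{A_P}\theta(P\setminus H)$. The target is affine over the affine
space $P\setminus H$, so it is affine. The same holds with primes, and both
maps are injective on the complement of all four divisors. Combine
Lemma~\ref{artin}, Lemma~\ref{mix} and \eqref{hodge}.
\end{proof}

\section{Bundles on the sphere}\label{bundles}

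\topic{The stack.}\label{stack}
Let $\fB$ be the smooth stack of $G$-bundles on $\bP^1$ with a reduction to
$U^-$ at $\infty$ and, if $\cF=\Fl$, a reduction to $B$ (a \emph{flag}) at $0$.
The torus $T$ acts on it by conjugation of the structure group, and
$\bC^\times$ acts by rotating $\bP^1$. Modification of the trivial bundle at
$0$ defines an equivariant map $j:\cF\to\fB$. We use two standard facts
\cite{ls,ks}.

\smallskip\noindent
(i) The Birkhoff decomposition stratifies $\fB$ by smooth substacks
$Z^w_\circ$, of codimension $\ell(w)$, whose unique point is $j(w)$. If $Z^w$
is the closure of $Z^w_\circ$, then $X_w\cap j^{-1}(Z^w)=\{w\}$.

\smallskip\noindent
(ii) There is a line bundle $L$ on $\fB$, of positive level, with $j^*L$ ample.
For each $w$, it has a section over $Z^w$ whose zero set is
$Z^w\setminus Z^w_\circ$. (The section is the coordinate of extremal weight
$w$ in the corresponding integrable representation.)

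\smallskip
Place a copy of $\Gr$ at the point $z=1$. Simultaneous modification at $1$ and
at $0$ gives a $T$-equivariant map
\[
m:\Gr\times\cF\longrightarrow\fB .
\]
The restriction of $m^*L$ to a product of Schubert varieties is ample, since it
is an external product of ample line bundles.

For a $T$-equivariant perfect complex $\xi$ on $\fB$ and $a\in K_0^T(\cF)$, put
$\langle a,\xi\rangle=\chi_T(a\otimes j^*\xi)\in R_T$.

\begin{lemma}\label{fusion}
For $a\in K^T_0(\Gr)$ and $b\in K_0^T(\cF)$, we have
$\langle a\cdot b,\xi\rangle=\chi_T\big((a\boxtimes b)\otimes m^*\xi\big)$.
\end{lemma}

\begin{proof}
Both sides are $R_T$-bilinear, so by localisation we may take $a=[z^\mu]$ and
$b=[w]$. The bundles $m(z^\mu,w)$ and $j(z^\mu w)$ are isomorphic by the
transformation $((z-1)/z)^\mu$. This commutes with $T$ and equals $1$ at
$\infty$. So the fibres of $\xi$ at the two points have the same character.
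\end{proof}

Now let $A=U^-$, identified $T$-equivariantly with its Lie algebra, and define
\[
M:A\times\tX_u\times\tX_v\longrightarrow\fB,\qquad
(g,x,x')\longmapsto m\big(g\,\pi(x),\pi(x')\big).
\]

\begin{lemma}\label{smooth}
The maps $M$ and $j\pi:\tX_v\to\fB$ are smooth, and so are their restrictions
to all intersections of Bott--Samelson boundary divisors.
\end{lemma}

\begin{proof}
Let $\fB'$ classify bundles with a reduction to $U^-$ at $\infty$ and flags at
both $0$ and $1$. Consider the open substack where the bundle is trivial and
both flags are opposite to the reduction at $\infty$. The automorphisms $U^-$
move the flag at $0$ to $B$ in a unique way, and the flag at $1$ is then $gB$
for a unique $g\in U^-$. So this open substack is $A$.

Each simple affine root defines, at $0$ and at $1$, a correspondence of
elementary modifications from $\fB'$ to itself. Both its projections are
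$\bP^1$-bundles. Compose these correspondences along the word for $u$ at $1$,
and along the word for $v$ at $0$. We get a stack with two smooth projections
to $\fB'$. The pre-image of $A$ under the first is $A\times\tX_u\times\tX_v$.
The map $M$ is the second projection, followed by the smooth map $\fB'\to\fB$.

An intersection of boundary divisors is obtained in the same way from
sub-words. For $j\pi$, omit the flag at $1$; then $A$ is replaced by a point.
\end{proof}

\topic{The dual classes.}
Take a resolution $\rho:\tZ^w\to Z^w$ which is an isomorphism over $Z^w_\circ$,
and in which the complement of $Z^w_\circ$ is a simple normal crossing divisor.
We use one that is functorial for smooth maps \cite[Ch.~3]{kollar}. It is then
defined on the stack, and equivariant for $T\times\bC^\times$. Let $\mathbb L$
be the cotangent complex of $\tZ^w\to\fB$, with logarithmic poles along the
boundary divisor, and put
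\[
S^w=\sum\nolimits_p(-q)^p\,[R\rho_*\Lambda^p\mathbb L],
\]
using derived exterior powers.

In concrete terms, let $N:V\to\fB$ be a smooth map from a variety, and put
$Y=V\times_\fB\tZ^w$. Let $E'\subset Y$ be the pre-image of the boundary of
$\tZ^w$. Then
\[
N^*S^w=\rho_*\lambda\big(\Omega^1_Y(\log E')\big)\big/\lambda(\Omega^1_V).
\]
Suppose also that $\partial\subset V$ is a simple normal crossing divisor on
whose strata $N$ is smooth, and let $E\subset Y$ be its pre-image. Then $E+E'$
has simple normal crossings. By the residue sequences,
$\Omega^1_Y(\log(E+E'))-\Omega^1_Y(\log E')$ is the pull-back of the class
$\Omega^1_V(\log\partial)-\Omega^1_V$. Therefore
\begin{equation}\label{transv}
\Lambda(V;\partial,\emptyset)\cdot N^*S^w=\rho_*\Lambda(Y;E,E').
\end{equation}

\begin{lemma}\label{dual}
$\langle C_v,S^w\rangle=\delta_{vw}$.
\end{lemma}

\begin{proof}
Apply \eqref{transv} to $N=j\pi$ on $V=\tX_v$. The pairing is
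$\chi_T(Y,\Lambda(Y;E,E'))$. The connected group $T$ acts trivially on
$H^*(Y;E,E')$, so this is the number \eqref{hodge}. If $v=w$, then $Y$ is a
point, by (\ref{stack}.i), and the pairing is $1$.

In general, let $\iota$ be the inclusion of
$Y^\circ=X_v^\circ\cap j^{-1}(Z^w_\circ)$ in the cell $X_v^\circ$. As
$Y\setminus E$ is proper over the cell, \eqref{two} gives
$H^*(Y;E,E')=H^*_c(X_v^\circ,R\iota_*\bQ)$. A one-parameter subgroup of
$T\times\bC^\times$ contracts the cell to $v$ and preserves $Y^\circ$. By the
contraction principle \cite{dg}, this compactly supported cohomology is the
co-stalk of $R\iota_*\bQ$ at $v$. If $v\ne w$, then $v\notin Y^\circ$, and the
co-stalk vanishes by base change.
\end{proof}

\begin{proof}[Proof of (\ref{main})]
By Lemmas \ref{dual} and \ref{fusion},
\[
c_{uv}^w=\langle C_u\cdot C_v,S^w\rangle=
\chi_T\big((C_u\boxtimes C_v)\otimes m^*S^w\big).
\]
Put $V=A\times\tX_u\times\tX_v$ and $\cY=V\times_\fB\tZ^w$, using the map $M$.
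By Lemma~\ref{smooth}, $\cY$ is smooth of pure dimension $\dim A+d$, and it
carries divisors $E,E'$ as above. It is projective over $A$.

The class $\Lambda(V;\partial,\emptyset)$ is the external product of
$\lambda(\Omega_A^1)$ with the classes on $\tX_u$ and $\tX_v$ that define $C_u$
and $C_v$. Push \eqref{transv} forward to $A$ and restrict to $g=1$. This shows
that $c_{uv}^w$ is the class $c$ of (\ref{setup}). The weights of $A$ are the
negative roots, so we take $\beta_i=-\alpha_i$; the two definitions of $s_i$
then agree.

It remains to check the hypothesis of Proposition~\ref{equiv}. The variety
$\cY\setminus E$ maps properly to the affine space
$Q=A\times X_u^\circ\times X_v^\circ$. The variety $\cY\setminus E'$ maps
properly to
\[
Q'=\big\{(g,x,x')\in A\times X_u\times X_v\ :\ m(gx,x')\in Z^w_\circ\big\}.
\]
By (\ref{stack}.ii), $Q'$ is obtained from a closed subvariety of
$A\times X_u\times X_v$ by removing the zeros of a section of a line bundle
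which is ample relative to $A$. So $Q'$ is affine. Both maps are injective on
$\cY^\circ$, because the resolutions are isomorphisms there.
\end{proof}

\part{Twistings and quantum products}

\section{Twistings as characters}\label{twist}

A twisting $\tau$ of level $\kappa$ on $G_c$ transgresses to the line bundle
$L^\kappa$ on $\Gr$, where $L$ now denotes the ample generator, linearised
trivially at the base point. The weight of $T$ on its fibre at $z^\mu$ is
linear in $\kappa\mu$. By (\ref{product}), the map
\[
\chi_\kappa:K_0^T(\Gr)\longrightarrow R_T,\qquad
a\longmapsto\chi_T(a\otimes L^\kappa),
\]
is therefore a ring homomorphism. This is how twisted $K$-theory sees the loop
group. For instance, after forgetting the $T$-action, the Rothenberg--Steenrod
spectral sequence computes ${}^\tau\!K_*(G_c)$ from the Tor groups of the two
modules $\chi_0$ and $\chi_\kappa$ over the Pontryagin ring \cite{douglas}.

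For $\kappa\ge0$, the element $D^\kappa_w=\chi_\kappa(O_w)$ is the character of
the dual Demazure module $H^0(X_w,L^\kappa)$, with the energy grading
forgotten \cite{kumar1}. Corollary~\ref{cor} thus says the following about
loop group representations.

\begin{proposition}
For $u,v\in\Gr$ there is a unique finite expansion
$D_u^\kappa D^\kappa_v=\sum_wo_{uv}^wD_w^\kappa$, with $o_{uv}^w\in R_T$, valid
at all levels $\kappa\ge0$ at once. Each
$(-1)^{\ell(u)+\ell(v)-\ell(w)}o_{uv}^w$ is a polynomial in the
$e^{\alpha_i}-1$ with non-negative coefficients.
\end{proposition}

\begin{proof}
Only uniqueness needs comment. Write a class as a combination of fixed points
$[z^\mu]$. The weights of $L$ at these points are distinct, so by Vandermonde's
determinant a class killed by every $\chi_\kappa$ is zero.
\end{proof}

\section{Quantum $K$-theory of flag varieties}

\topic{The product.}
Let $X$ be the quotient of $G$ by a parabolic subgroup containing $B$. In this
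section $u,v,w$ are $T$-fixed points of $X$. We write $X_w$ for the closure of
the $B$-orbit of $w$, of dimension $\ell(w)$, and $X^w$ for the closure of its
$B^-$-orbit. The classes $O^w=[\cO_{X^w}]$ form a basis of $K_T(X)$. The dual
basis consists of the ideal sheaves $I_w$ of the boundaries of the $X_w$
\cite{brion,agm}.

Let $\mathcal M_\delta$ be the stack of genus zero stable maps to $X$ of degree
$\delta$, with three marked points $x_1,x_2,x_3$. It is smooth and proper, with
projective coarse space and normal crossing boundary, and has dimension
$\dim X+\int_\delta c_1(X)$ \cite{fp}. Let $D\subset\mathcal M_\delta$ be the
boundary divisor on which a node separates $x_3$ from both $x_1$ and $x_2$. In
Givental's quantum $K$-ring \cite{giv2}, the coefficient of $O^w$ in the degree
$\delta$ part of $O^u\star O^v$ is \cite[\S5]{bm}
\begin{equation}\label{N}
N_{uv}^{w,\delta}=\chi_T\big(\mathcal M_\delta,\ [\cO(-D)]\cdot
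\ev_1^*O^u\cdot\ev_2^*O^v\cdot\ev_3^*I_w\big).
\end{equation}

\begin{theorem}\label{qk}
With $d=\ell(w)+\int_\delta c_1(X)-\ell(u)-\ell(v)$, we have
\[
(-1)^dN_{uv}^{w,\delta}\in
\bZ_{\ge0}\big[e^{-\alpha_1}-1,\dots,e^{-\alpha_r}-1\big].
\]
\end{theorem}

For $G/B$ this is equivalent, through \cite{kato}, to the statement about
structure sheaves on $\Gr$ in Corollary~\ref{cor}. Passing to a partial flag
variety adds together constants of both signs, so we argue directly. Only the
lowest Hodge piece is involved, and Lemma~\ref{artin} is replaced by the
following form of Kawamata--Viehweg vanishing.

\begin{lemma}\label{kv}
Let $Y$ be a smooth, connected, proper Deligne--Mumford stack of dimension $n$,
with projective coarse space. Let $E$ be a reduced normal crossing divisor
which is the support of an effective, nef and big divisor $\Delta$. Then
$H^i(Y,\cO(-E))=0$ for $i\ne n$.
\end{lemma}

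\begin{proof}
We use bars for images in the coarse space, which has quotient singularities.
The groups in question are the $H^i(\bar Y,\cO(-\bar E))$, and they are dual to
the $H^{n-i}(\bar Y,\cO(K_{\bar Y}+\bar E))$. For small rational
$\varepsilon>0$, the pair $(Y,E-\varepsilon\Delta)$ is Kawamata log terminal,
and hence so is $(\bar Y,\bar E-\varepsilon\bar\Delta)$. Now
$K_{\bar Y}+\bar E$ is the log canonical divisor of this pair, plus the nef and
big divisor $\varepsilon\bar\Delta$. Its higher cohomology vanishes by
\cite[1-2-5, 1-2-6]{kmm}.
\end{proof}

\topic{Givental's contraction.}\label{contraction}
Embed $X$ in $\bP(V)$ by an irreducible representation $V$, and let $n$ be the
degree of $\delta$ in this embedding. The domain of a stable map $F$ has a
unique \emph{central} component, on which the three marked points have distinct
projections. Give it the coordinate $z$ in which these are $0,1,\infty$.
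Represent $F$ on this component by a $V$-valued polynomial $F_0(z)$ without
zeros. Let the trees attached at finite points $z_k$ have degrees $n_k$. By
\cite[Main Lemma]{giv1} (see also \cite[Lemma 2.6]{lly}), the formula
\[
\varphi(F)=\Big[F_0(z)\prod\nolimits_k(z-z_k)^{n_k}\Big]
\]
defines an equivariant morphism
$\varphi:\mathcal M_\delta\to\Pi:=\bP\big(V[z]_{\le n}\big)$. It is injective
on maps with smooth domain.

The coefficient of $z^n$ in $\varphi(F)$ vanishes exactly when a tree of
positive degree is attached at $\infty$. By stability, this happens exactly on
$D$. Away from $D$, that coefficient spans the line $\ev_3(F)$. The coordinate
of extremal weight $w$ on $V$ vanishes on $X_w$ exactly along its boundary.
Applying it to the coefficient of $z^n$ defines a $T$-invariant hyperplane
$\Pi_0\subset\Pi$. Within $\ev_3^{-1}(X_w)$, the set $\varphi^{-1}(\Pi_0)$ is
thus the union of $D$ with the pre-image of the boundary of $X_w$.

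\begin{proof}[Proof of (\ref{qk})]
Choose Bott--Samelson resolutions $\tX^u$, $\tX^v$ and $\tX_w$, all with
projection called $\pi$. The first two are equivariant for $B^-$, and the last
for $B$. Let $A=U\times U$, and let $\cY$ classify the data
\[
(g,g')\in A,\quad F\in\mathcal M_\delta,\quad
(y_1,y_2,y_3)\in\tX^u\times\tX^v\times\tX_w
\]
satisfying
\[
\ev_1F=g\,\pi(y_1),\qquad\ev_2F=g'\pi(y_2),\qquad\ev_3F=\pi(y_3).
\]
Let $E\subset\cY$ be the pre-image of $D$, together with that of the boundary
of $\tX_w$.

The map $\ev_3$ is $G$-equivariant with homogeneous target, so it is smooth on
every stratum of $\mathcal M_\delta$. For the same reason
$G\times^{B^-}\tX^u\to X$ is smooth, and hence so is its restriction to the
open subset $U\times\tX^u$; likewise for $v$. It follows that $\cY$ is smooth
of pure dimension $\dim A+d$, and that $E$ has normal crossings. It also
follows that there is a dense, invariant open substack $\cY'$ on which $F$ has
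smooth domain and the $y_i$ lie in the open cells.

The projection $f:\cY\to A$ is proper. We have $O^u=\pi_*[\cO]$,
$O^v=\pi_*[\cO]$ and $I_w=\pi_*[\cO(-\partial)]$. Base change and \eqref{N}
therefore give
\[
N_{uv}^{w,\delta}=f_*[\cO(-E)]\in K_T(A)=R_T .
\]

Now apply the construction (\ref{setup}), with $\beta_i=\alpha_i$,
$E'=\emptyset$ and $q=0$. It applies without change to the Deligne--Mumford
stack $\cY$, as does Lemma~\ref{mix}. The coefficient $c_J$ of
$\prod(e^{-\alpha_i}-1)^{J_i}$ in $N_{uv}^{w,\delta}$ then satisfies
\[
(-1)^{|J|}c_J=\chi\big(Y_J,\cO(-E-H)\big),\qquad\dim Y_J=d+|J|.
\]

The contraction induces a map $Y_J\to\Pi_P$. The map $(f,\varphi)$ is injective
on $\cY'$, and for general $\theta$ the complement of $\cY'_P$ meets $Y_J$ in
smaller dimension. So $Y_J\to\Pi_P$ is generically finite on each component.
For large $k$, the divisor $(\Pi_0)_P+kH$ is ample on $\Pi_P$. Its pull-back to
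$Y_J$ is nef and big, and by (\ref{contraction}) its support is $E+H$.

Lemma~\ref{kv}, applied to each component, shows that the Euler characteristic
has sign $(-1)^{d+|J|}$. Thus $(-1)^dc_J\ge0$, and Lemma~\ref{poly} completes
the proof.
\end{proof}

\begin{remark}
By Serre duality, $|c_J|$ is the dimension of the space of top-degree forms on
$Y_J$ with logarithmic poles along $E+H$. For $\delta=0$, the argument reduces
to that of \cite{brion,agm}.
\end{remark}

\section{A worked example: $G_c=\mathrm{SU}(2)$}

Here $\Gr$ has one cell in each dimension, which we use as its label, and
$X_1=\bP^1$. Put $a=e^\alpha$ and $s=(a-1)/(1-qa)$. Let $x$ be the class of the
fixed point in the $1$-cell. Localisation gives
\[
C_1=\frac{(1-qa)\,x-(1-q)}{1-a}.
\]
Computing $C_2$ and $C_3$ in the same way on their Bott--Samelson resolutions,
one finds
\begin{equation}\label{su2}
C_1\cdot C_1=(1+qs)\,\big(q\,C_0-C_1+C_2\big)-s\,C_3 .
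\end{equation}
The signs are those of Theorem~\ref{main}, with $d=2,1,0,-1$ for $w=0,1,2,3$.

The terms free of $s$ can be seen directly. The bundle $m(gx_1,x_2)$ is
non-trivial along a conic in $X_1\times X_1=\bP^1\times\bP^1$, and $E$ consists
of one line from each ruling.

For $w=0$ we can take $Y_0=\bP^1\times\bP^1$, with $E'$ the conic. The group
$H^2(Y_0;E,E')$ has rank one and type $(1,1)$, which gives the coefficient $q$.
For $w=1$, the variety $Y_0$ is the conic, $E$ is two points and $E'$ is one
point. We get the cohomology of $\bC$ relative to two points, which has rank
one, in degree $1$, and type $(0,0)$. This gives the coefficient $-1$. For
$w=2$, $Y_0$ is a point.

Taking the lowest and the highest Hodge pieces in \eqref{su2} gives
\[
I_1\cdot I_1=-I_1+I_2-(a-1)I_3,\qquad O_1\cdot O_1=a\,O_2-(a-1)\,O_3 .
\]
The class $O_2$ is $G$-invariant, and $O_3=O_1\cdot O_2$. After dividing by
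$O_2^2$ and inverting $a$, the second formula becomes the familiar relation
\[
O^1\star O^1=(1-e^{-\alpha})\,O^1+e^{-\alpha}\,\mathsf Q
\]
in the quantum $K$-ring of $\bP^1$, with $O^1=O_1/O_2$ and Novikov variable
$\mathsf Q=1/O_2$. Its signs agree with Theorem~\ref{qk}.

\end{document}
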